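\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Optimal $L_p$ rates for the Gaussian coupling of multivariate empirical distribution functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how closely the empirical process of $N$ independent observations from an arbitrary law on $\R^d$, $d\ge2$, can be coupled with its limiting Brownian bridge. For every law we construct a coupling whose error is of order at most $N^{-1/2}(\log N)^{d-1/2}$ at each point and $N^{-1/2}(\log N)^{d}$ in the uniform norm. The uniform bound extends the theorems of Koml\'os, Major and Tusn\'ady ($d=1$) and of Tusn\'ady ($d=2$, uniform law) to all dimensions and all laws. We also exhibit a law on the unit cube for which every coupling has $L_2$ error of order at least $N^{-1/2}(\log N)^{d-1/2}$. This determines the optimal distribution-free rate in $L_p$ for $2\le p<\infty$. The coupling is a Skorokhod embedding in which the fluctuation of each stopping time is absorbed by the Gaussian variables already constructed. The lower bound adds up third cumulants of piecewise linear test functions over logarithmically many scales.
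\end{abstract}

\section{Introduction}

Strong approximation places a random sample and a Gaussian process on one probability space, so that questions about the sample become questions about the Gaussian process up to a controlled error. Let $X_1,\dots,X_N$ be independent with law $\mu$ on $\R^d$ and distribution function $F$. The discrepancy function of the sample is
\[
D_N(x):=\sum_{i=1}^N\big(\chi(X_i\le x)-F(x)\big),\qquad x\in\R^d .
\]
The empirical process $N^{-1/2}D_N$ converges in law to the $\mu$-bridge $B$, the centered Gaussian process with covariance $F(x\wedge y)-F(x)F(y)$. For a law on $[0,1]^d$ we measure the speed of convergence by the minimal coupling error
\begin{equation}\label{def}
\mathcal E_N(\mu,L_p):=\inf\ \E\,\big\|D_N-\sqrt N\,B\big\|_{L_p([0,1]^d)} ,
\end{equation}
where the infimum is taken over all couplings of the sample and $B$. Thus $N^{-1/2}\mathcal E_N$ is the Wasserstein distance in the multivariate Donsker theorem.

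Koml\'os, Major and Tusn\'ady \cite{KMT} proved that for $d=1$ the uniform error $\sup|D_N-\sqrt NB|$ can be made $O(\log N)$ for every law. Tusn\'ady \cite{Tu} obtained $O((\log N)^2)$ for the uniform law on the square, see \cite{CL} for a full proof. In higher dimensions the classical dyadic constructions lose a power of $N$. For the uniform law, Massart \cite{Ma} and Rio \cite{Rio} reach $N^{1/2-1/(2d)}$ up to logarithms. For arbitrary laws, Borisov \cite{Bo} obtained
\begin{equation}\label{borisov}
N^{1/2-1/(2(2d-1))}\log N .
\end{equation}
On the other side, Beck's lower bound \cite{Be} is only $(\log N)^{(d-1)/2}$. Finding the true rate is a long-standing problem. We refer to \cite{CY,CMU} for recent work on such couplings.

This paper has two goals. The first is the sharp relation
\begin{equation}\label{main1}
\sup_\mu\ \mathcal E_N(\mu,L_p)\asymp(\log N)^{d-1/2},\qquad d\ge2,\quad 2\le p<\infty .
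\end{equation}
The lower bound is attained by a single law for all large $N$. The second goal is to replace \eqref{borisov} by the upper bound in
\begin{equation}\label{main2}
(\log N)^{d-1/2}\lesssim\sup_\mu\ \mathcal E_N(\mu,L_\infty)\lesssim(\log N)^{d}.
\end{equation}
One coupling gives both upper bounds, and no regularity of $\mu$ is required, see Theorem~\ref{upper}. In the uniform norm we do not determine the exact exponent: a factor $\sqrt{\log N}$ remains in \eqref{main2}.

For the upper bounds we order the space by the last coordinate and decompose boxes in the other $d-1$ coordinates dyadically. This reduction comes from Nikolov's work \cite{Ni} on combinatorial discrepancy, which builds on \cite{MNT}. It leads to partial sums of independent vectors whose dimension is a power of $N$. Multidimensional theorems such as Zaitsev's \cite{Za} do not help here, because their constants depend on the dimension. We use a Skorokhod embedding instead. Martingale embeddings were applied to high-dimensional central limit theorems by Eldan, Mikulincer and Zhai \cite{EMZ}. The usual loss of a power of $N$ in Skorokhod's method is caused by the accumulated fluctuation of the stopping times. We compensate each fluctuation at once, by a small linear change of the Gaussian variables built so far. The change is spread over all scales by means of the least mean squares filter of Widrow and Hoff \cite{WH}.

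For the lower bound we use orthogonal functions on boxes of equal volume, as introduced by Roth \cite{Ro} and applied to couplings by Beck \cite{Be}. Our law is a mixture of finite point sets of geometrically growing size. Each of about $\log N$ of these sets forces an error of order $(\log N)^{d-1}$ through the skewness of its point counts, and these errors are orthogonal.

Section~2 contains the deterministic estimates for the filter. Section~3 constructs the coupling for partial sums. In Section~4 we pass to Poisson processes and then to samples of fixed size. Section~5 proves the lower bound and completes the proof of \eqref{main1} and \eqref{main2}.

\medskip\noindent
{\bf Notation.} Inequalities and minima of vectors are taken coordinatewise, $\one=(1,\dots,1)$, and $\chi$ denotes an indicator. We write $|\cdot|$ for Euclidean norms, $|\cdot|_\infty$ for the maximum norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. The relation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. Constants are absolute in Sections~2 and~3. Later they may depend on $d$ and on the parameters $A$ and $p$ in the statements, but never on $N$ or $\mu$. Probability spaces are enlarged whenever we sample from a conditional law.

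\section{Linear prediction on many scales}

\subsection{The filter and its residuals}

Let $v_1,\dots,v_K$ be unit vectors in a Euclidean space $\mathcal V$. Fix $0<\alpha_0\le1/2$ and an integer $m_*\ge0$ with $4^{m_*}\ge K$. Put $\alpha_m=4^{-m}\alpha_0$. The sequences $f_m=(\alpha_m(1-\alpha_m)^k)_{k\ge0}\in\ell_2$ satisfy
\begin{equation}\label{kappa}
\kappa_{m,n}:=\ip{f_m}{f_n}=\frac{\alpha_m\alpha_n}{\alpha_m+\alpha_n-\alpha_m\alpha_n},
\qquad \tfrac12\min\{\alpha_m,\alpha_n\}\le\kappa_{m,n}\le\min\{\alpha_m,\alpha_n\}.
\end{equation}
Let $H_0=\mathcal V\otimes\operatorname{span}\{f_0,\dots,f_{m_*}\}$. Adjoin orthonormal vectors $e_1,\dots,e_K$ and put $H_i=H_0\oplus\operatorname{span}\{e_1,\dots,e_i\}$ and $H=H_K$. For $y\in H$ we write $y_i=\ip y{e_i}$.

For $0\le m\le m_*$ define linear maps $\Lambda^m_i:\mathcal V\to H_i$ by
\begin{equation}\label{Lambda}
\Lambda^m_0\theta=\theta\otimes f_m,\qquad
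\Lambda^m_i\theta=\alpha_m\ip{v_i}\theta e_i+\Lambda^m_{i-1}\big(\theta-\alpha_m\ip{v_i}\theta v_i\big).
\end{equation}
Induction on $i$ and \eqref{kappa} give
\begin{equation}\label{iso}
\ip{\Lambda^m_i\theta}{\Lambda^n_i\theta'}=\kappa_{m,n}\ip\theta{\theta'} .
\end{equation}
For $j\le i$, the orthogonal projection of $\Lambda^m_i\theta$ onto $H_j$ has the form $\Lambda^m_j\theta'$ with $|\theta'|\le|\theta|$. We set
\[
q^m_i:=\Lambda^m_{i-1}v_i\in H_{i-1}\quad(0\le m\le m_*),\qquad q^{m_*+1}_i:=0,\qquad r^m_i(y):=\ip y{e_i-q^m_i}.
\]
Then $|q_i^m|^2\le\alpha_m$. The number $\ip y{q^m_i}$ is a prediction of $y_i$ from the earlier coordinates of $y$, and $r^m(y)\in\R^K$ is the vector of residuals.

\begin{defi}
A vector $y\in H$ is \emph{admissible} if $|r^m(y)|^2\le5/\alpha_m$ and $|r^m(y)|_\infty\le2$ for $0\le m\le m_*+1$.
\end{defi}

\begin{lem}\label{filter}
Let $0\le m,n\le m_*$ and $1\le i,k\le K$.

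{\rm(i)} For every $y\in H$ we have $|r^m(y)|\le2|y|$.

{\rm(ii)} The vectors $\sum_{j\le k}\ip\theta{v_j}e_j$ with $|\theta|\le1$ and the vectors $q^n_i/\alpha_n$ are admissible.

{\rm(iii)} We have $\sum_j\ip{q^n_i}{q^m_j}^2\le2\kappa_{m,n}$ and $\sum_j\ip{e_i}{q^m_j}^2\le\alpha_m$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_m$, $r_j=r^m_j(y)$ and $s_j=(\Lambda^m_j)^\top y$. By \eqref{Lambda},
\[
r_j=y_j-\ip{s_{j-1}}{v_j},\qquad s_j=s_{j-1}+\alpha r_jv_j .
\]
Hence $|s_j|^2-|s_{j-1}|^2\le\alpha y_j^2-\alpha(1-\alpha)r_j^2$. By \eqref{iso}, $|s_0|^2$ is at most $\alpha$ times the squared norm of the $H_0$-component of $y$. Summation gives (i).

Suppose that $y_j=\ip\theta{v_j}$ for $k_1<j\le k_2$. For these $j$ we have $r_j=\ip{\theta-s_{j-1}}{v_j}$ and $|\theta-s_j|^2\le|\theta-s_{j-1}|^2-\alpha r_j^2$. Therefore
\begin{equation}\label{energy}
\max\{|r_j|,|\theta-s_j|\}\le|\theta-s_{k_1}|,\qquad \sum_{k_1<j\le k_2}r_j^2\le|\theta-s_{k_1}|^2/\alpha .
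\end{equation}
For the first vector in (ii), apply this on $(0,k]$, where $s_0=0$. Then apply it on $(k,K]$ with $0$ in place of $\theta$, using $|s_k|\le2$.

Now let $y=q^n_i$ and $\kappa=\kappa_{m,n}$. For $j<i$ the projection of $y$ onto $H_j$ is $\Lambda^n_j\theta'$ with $|\theta'|\le1$. So $y_j=\alpha_n\ip{v_j}{\theta'}$, and \eqref{Lambda}, \eqref{iso} give
\[
\ip y{q^m_j}=\frac{\kappa(1-\alpha_n)}{\alpha_n}\,y_j,\qquad r_j=\frac{\kappa}{\alpha_m}\,y_j\qquad(j<i).
\]
For $j\ge i$ we have $y_j=0$ and $\ip y{q^m_j}=-r_j$. Since $s_{i-1}=\kappa v_i$, \eqref{energy} yields $|r_j|\le\kappa$ for $j\ge i$ and $\sum_{j\ge i}r_j^2\le\kappa^2/\alpha_m$. With $|y|^2\le\alpha_n$ and \eqref{kappa} we obtain $|r^m(y)|_\infty\le\alpha_n$, $|r^m(y)|^2\le2\alpha_n^2/\alpha_m$ and the first bound in (iii).

On the level $m_*+1$ the residuals are the coordinates $y_j$. For both vectors in (ii) these are bounded by $1$, and their squares sum to at most $1/\alpha_{m_*}$. This completes (ii). Finally, for $y=e_i$ we have $s_i=\alpha v_i$, and \eqref{energy} gives the second bound in (iii).
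\end{proof}

\subsection{Almost orthogonality of the scales}

The next lemma is an estimate of paraproduct type. We use the Cotlar--Stein lemma \cite[Chapter VII]{St} in the following form: if $\|T_mT_n^\top\|$ and $\|T_m^\top T_n\|$ are $O(2^{-|m-n|})$, then $\|\sum_mT_m\|=O(1)$.

\begin{lem}\label{para}
Let $\gamma^m\in\R^K$ satisfy $|\gamma^m|\lesssim\alpha_m^{-1/2}$ and $|\gamma^m|_\infty\lesssim1$ for $0\le m\le m_*$. Put $t_i=\sum_m\gamma^m_iq^m_i$ and define $T:H\to\R^K$ by $Ty=(\ip{t_i}y)_i$. Then
\[
\sum_i|t_i|^2\lesssim m_*+1,\qquad \|T\|\lesssim1,\qquad \max_i|t_i|+\max_j|Te_j|\lesssim\sqrt{\alpha_0}.
\]
\end{lem}

\begin{proof}
By \eqref{iso}, $\sum_i|t_i|^2=\sum_{m,n}\kappa_{m,n}\ip{\gamma^m}{\gamma^n}\lesssim\sum_{m,n}2^{-|m-n|}$. The last assertion follows from $\sum_m\sqrt{\alpha_m}\le2\sqrt{\alpha_0}$ and Lemma~\ref{filter}(iii).

Let $Q_m$ be the matrix with columns $q^m_i$. Lemma~\ref{filter}(i) gives $\|Q_m\|\le3$. We have $T=\sum_mT_m$ with $T_m=\Gamma_mQ_m^\top$ and $\Gamma_m=\operatorname{diag}(\gamma^m)$. For $m\le n$, Lemma~\ref{filter}(iii) and $|q^n_i|^2\le\alpha_n$ give
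\begin{align*}
\|T_mT_n^\top\|&\le|\gamma^n|_\infty\|\Gamma_mQ_m^\top Q_n\|_{HS}\lesssim|\gamma^m|\sqrt{\alpha_n}\lesssim2^{m-n},\\
\|T_m^\top T_n\|&\le\|Q_m\|\,|\gamma^n|_\infty\|\Gamma_mQ_n^\top\|_{HS}\lesssim|\gamma^m|\sqrt{\alpha_n}\lesssim2^{m-n}.
\end{align*}
The Cotlar--Stein lemma finishes the proof.
\end{proof}

Two operators will enter the $i$th step of the coupling. The first is the orthogonal projection $\Pi_i$ of $H$ onto $h_i^\perp$, where $h_i:=e_i-q^0_i$. Note that $|h_i|\ge1$. The second is
\begin{equation}\label{E}
E_i:=\frac12\sum_{m=0}^{m_*}(q^m_i-q^{m+1}_i)(q^m_i+q^{m+1}_i)^\top .
\end{equation}
It satisfies $\|E_i\|\le3\alpha_0$ and, by telescoping, $E_i+E_i^\top=q^0_i(q^0_i)^\top$.

\begin{lem}\label{sweep}
Let $y\in H_k$ be admissible. Put $y^k=y$ and $y^{i-1}=\Pi_iy^i$ for $i=k,\dots,1$. Then
\begin{equation}\label{sw1}
|y^0-y|^2+\sum_{i\le k}|y^i-y^{i-1}|^2\lesssim1/\alpha_0,\qquad \max_i|\ip{y^0-y}{e_i}|\lesssim1 .
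\end{equation}
Moreover, $E_i^\top y^{i-1}=\sum_{m\le m_*}\gamma^m_iq^m_i$ for $i\le k$, where $\gamma^m_i=0$ for $i>k$ and
\begin{equation}\label{sw2}
|\gamma^m|\lesssim\min\{\alpha_m^{-1/2},|y|\},\qquad|\gamma^m|_\infty\lesssim1 .
\end{equation}
\end{lem}

\begin{proof}
Let $b^i=y^i-y$ and $r^m=r^m(y)$. The two terms in $b^{i-1}=\Pi_ib^i-r^0_ih_i/|h_i|^2$ are orthogonal, so
\[
|b^{i-1}|^2\le|b^i|^2-|b^i-\Pi_ib^i|^2+(r^0_i)^2 .
\]
As $b^k=0$, both $\max_i|b^i|^2$ and $\sum_i|b^i-\Pi_ib^i|^2$ are at most $|r^0|^2$. This gives the first part of \eqref{sw1}.

Put $c^m_i=\ip{b^{i-1}}{q^m_i}$ for $i\le k$. Then $|c^0_i|\le|r^0|\sqrt{\alpha_0}\lesssim1$. Since $y^{i-1}\perp h_i$, and $h_j\perp e_i$ for $j<i$, we have
\[
c^0_i=r^0_i+\ip{b^{i-1}}{e_i}=r^0_i+\ip{b^0}{e_i}.
\]
This proves the second part of \eqref{sw1} and shows $|c^0|\le2|r^0|$.

The vector $b^{i-1}$ is a combination of $h_i,\dots,h_k$. Its projection onto $H_{i-1}$ therefore lies in the range of $\Lambda^0_{i-1}$. By \eqref{iso}, $c^m_i=c^0_i\kappa_{0,m}/\kappa_{0,0}$ for $m\le m_*$, so $|c^m_i|\le|c^0_i|$ for all $m$. Finally, \eqref{E} allows us to take $\gamma^m=(\delta^m+\delta^{m-1})/2$, where $\delta^{-1}=0$ and
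\[
\delta^m_i=\ip{y^{i-1}}{q^m_i-q^{m+1}_i}=r^{m+1}_i-r^m_i+c^m_i-c^{m+1}_i\qquad(i\le k).
\]
Admissibility and Lemma~\ref{filter}(i) now give \eqref{sw2}.
\end{proof}

\section{A Gaussian coupling for partial sums of vectors}

\subsection{Probabilistic tools}

We use Bernstein's inequality for martingales in the following form. Let $Y_i$ be martingale differences with $\E(|Y_i|^p\mid\mathcal F_{i-1})\le p!\,c^{p-2}\sigma_i^2$ for $p=2,3,\dots$, where $\sigma_i$ is predictable. Then
\begin{equation}\label{bern}
\Pb\Big(\Big|\sum_iY_i\Big|>4(\sqrt{vu}+cu),\ \sum_i\sigma_i^2\le v\Big)\le2e^{-u},\qquad u,v>0 .
\end{equation}
Indeed, $\exp(\lambda\sum Y_i-2\lambda^2\sum\sigma_i^2)$ is a supermartingale for $|\lambda|\le1/(2c)$.

Next, let $S$ be a sum of independent centered Euclidean vectors of norm at most $b$, and suppose that the covariance of $S$ has operator norm at most $\sigma^2$. Talagrand's inequality \cite[Chapter 12]{BLM} gives
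\begin{equation}\label{tal}
\Pb\big(|S|>2\E|S|+C(\sigma\sqrt u+bu)\big)\le e^{-u}.
\end{equation}
For a centered Gaussian vector $S$ this holds with $b=0$. We also use Gaussian concentration for suprema and Dudley's entropy bound \cite[Chapters 5 and 13]{BLM}.

Finally, let $\beta$ be a standard Brownian motion and $\tau$ a stopping time with $|\beta(t)|\le1$ for $t\le\tau$. Optional stopping gives $\E(\tau-t)_+\le\Pb(\tau>t)$. Multiplying by $(p+1)pt^{p-1}$ and integrating, we get $\E\tau^{p+1}\le(p+1)\E\tau^p$. Hence
\begin{equation}\label{taumom}
\E\tau\le1,\qquad\E\tau^p\le p!\,\E\tau,\qquad p=1,2,\dots
\end{equation}

\subsection{One step}

For the rest of this section we assume in addition that $\tau\le\ell$, where $\ell\ge1$, and that $\rho:=\E\tau>0$. Put
\[
\xi=\beta(\tau),\qquad\zeta=\tau/\rho-1,\qquad\eta=\tau+2\rho .
\]
Then $|\zeta|\le\min\{\ell,\eta\}/\rho$, $\eta\le3\ell$ and $\E\eta^p\le C^pp!\,\rho$. The following lemma makes $\xi q+g$ exactly Gaussian by a correction whose conditional mean given $g$ is zero.

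\begin{lem}\label{step}
Let $q$ be a vector and $E$ a square matrix with $E+E^\top=qq^\top$ and $\|E\|\le\rho/(20\ell)$. There is a bounded random matrix $U=U(\tau)$ such that, with $\Sigma=\E UU^\top$,
\begin{equation}\label{U}
U=-\zeta E-\tfrac12(UU^\top-\Sigma),\qquad |U^\top y|\le2\rho^{-1}\eta\,|E^\top y|\quad\text{for all }y .
\end{equation}
If $g\sim N(0,\rho I)$ is independent of $\beta$, then $\xi q+g+Ug\sim N(0,\rho(I+qq^\top+\Sigma))$.
\end{lem}

\begin{proof}
We have $\|\zeta E\|\le1/20$. The map $U\mapsto-\zeta E-\frac12(UU^\top-\E UU^\top)$ preserves the set of measurable matrix functions of $\tau$ with $\sup\|U\|\le1/10$, and has Lipschitz constant at most $1/5$ there. Let $U$ be its fixed point. Then
\[
|U^\top y|\le|\zeta|\,|E^\top y|+\tfrac1{20}|U^\top y|+\tfrac1{20}\E|U^\top y| .
\]
Since $\E|\zeta|\le2$, taking expectations gives $\E|U^\top y|\le3|E^\top y|$. Inserting this proves \eqref{U}.

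Given $\beta$, the vector $g+Ug$ is centered Gaussian with covariance
\[
\rho(I+U)(I+U)^\top=\rho(I+qq^\top+\Sigma)-\tau qq^\top .
\]
So the characteristic function of $\xi q+g+Ug$ at $y$ is that of the claimed Gaussian law, multiplied by $\E\exp(\mathrm is\beta(\tau)+s^2\tau/2)$ with $s=\ip yq$. This factor equals $1$ by optional stopping.
\end{proof}

\subsection{The coupling}

\begin{prop}\label{sums}
Let $K\le e^\ell$, let $v_1,\dots,v_K$ be unit vectors, and let $\xi_1,\dots,\xi_K$ be independent copies of $\xi$. They can be coupled with independent $N(0,\rho)$ variables $g_1,\dots,g_K$ such that
\[
\Pb\Big(\Big|\sum_{i\le k}(\xi_i-g_i)\ip\theta{v_i}\Big|>C\sqrt{\ell u}\Big)\le Ce^{-u}
\]
for all $k\le K$, $|\theta|\le1$ and $1\le u\le\ell$.
\end{prop}

\begin{proof}
We use Section~2 with $\alpha_0=\rho/(60\ell)$ and $m_*=\lceil\ell\rceil$. Let $I_i$ be the orthogonal projection onto $H_i$.

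\emph{Step 1: construction.} Start with $g^0\sim N(0,\rho I_0)$. Given $g^{i-1}\sim N(0,\rho I_{i-1})$, take a new independent Brownian motion, with associated variables $\xi_i,\zeta_i,\eta_i$. Apply Lemma~\ref{step} in $H_{i-1}$ to $q^0_i$ and $E_i$. Extend the resulting matrices $U_i,\Sigma_i$ by zero to $H$. By sampling from the conditional law given the left-hand side, we write
\[
\xi_iq^0_i+g^{i-1}+U_ig^{i-1}=\tilde g^i+w_i ,
\]
where $\tilde g^i\sim N(0,\rho(I_{i-1}+q^0_i(q^0_i)^\top))$ and $w_i\sim N(0,\rho\Sigma_i)$ are independent. Take a new independent variable $z_i\sim N(0,\rho)$ and put $g^i=\Pi_i\tilde g^i+z_ih_i/|h_i|$. Since $\Pi_iq^0_i=\Pi_ie_i$, the covariance of $\Pi_i\tilde g^i$ is $\rho\Pi_iI_i\Pi_i$. Hence $g^i\sim N(0,\rho I_i)$, and
\begin{equation}\label{rec}
g^i=\Pi_i\big(g^{i-1}+\xi_ie_i+U_ig^{i-1}-w_i\big)+z_ih_i/|h_i| .
\end{equation}
The later steps depend only on $g^i$ and on new randomness, and $w_i$ is independent of $g^i$. Thus $w_1,\dots,w_K$ are independent. We define $g_i=\ip{g^K}{e_i}$. Let $\mathcal F_i$ be generated by $g^0$ and the first $i$ steps, and put $\Xi=g^0+\sum_{i\le K}\xi_ie_i$.

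\emph{Step 2: a martingale representation of the error.} Let $y\in H_k$ be admissible, let $y^i$ be as in Lemma~\ref{sweep}, and put $t_i=E_i^\top y^{i-1}$. Lemma~\ref{para} applies to these vectors. Pairing \eqref{rec} with $y^i$, summing, and using $\ip{y^{i-1}}{e_i}=\ip{y^0}{e_i}$, we obtain
\begin{equation}\label{dec}
\ip y{g^k-\Xi}=\ip{y^0-y}\Xi+\sum_{i\le k}z_i\frac{\ip{y^i}{h_i}}{|h_i|}-\sum_{i\le k}\ip{y^{i-1}}{w_i}+\sum_{i\le k}\ip{y^{i-1}}{U_ig^{i-1}} .
\end{equation}
By \eqref{sw1}, the first term is the sum of a Gaussian variable and of independent, uniformly bounded centered variables. Its variance is $O(\rho/\alpha_0)=O(\ell)$. The second term is Gaussian with variance $O(\ell)$, again by \eqref{sw1}. The third term is Gaussian, and by \eqref{U} and Lemma~\ref{para} its variance is
\[
\rho\sum_i\E|U_i^\top y^{i-1}|^2\lesssim\sum_i|t_i|^2\lesssim\ell .
\]

The last term in \eqref{dec} is a martingale. By \eqref{U} its increments are
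\[
Y_i=-\zeta_i\ip{t_i}{g^{i-1}}-\tfrac12\big(Y_i'-\E(Y_i'\mid\mathcal F_{i-1})\big),\qquad Y_i'=\ip{U_i^\top y^{i-1}}{U_i^\top g^{i-1}} .
\]
Let $\Omega_i\in\mathcal F_{i-1}$ be the event that $|\ip{q^m_i}{g^{i-1}}|\le2^{-m}\rho$ for all $m$, and let $\Omega=\bigcap_{i\le K}\Omega_i$. These Gaussian variables have variance at most $4^{-m}\rho^2/(60\ell)$, so $\Pb(\Omega^c)\lesssim e^{-\ell}$.

On $\Omega_i$ we have $|\ip{t_i}{g^{i-1}}|\lesssim\rho$ and $|E_i^\top g^{i-1}|\lesssim\rho\sqrt{\alpha_0}$. Using \eqref{U} and then $|t_i|\lesssim\sqrt{\alpha_0}$, we get
\[
|Y_i'|\lesssim\eta_i^2|t_i|\sqrt{\alpha_0}/\rho\lesssim\eta_i^2/\ell\lesssim\eta_i .
\]
We use the first of these bounds for two factors of $|Y_i'|^p$ and the last one for the others. It follows that on $\Omega_i$
\[
\E(|Y_i|^p\mid\mathcal F_{i-1})\le C^pp!\,\big(\rho^{-1}\ip{t_i}{g^{i-1}}^2+|t_i|^2\big),\qquad p\ge2 .
\]
Put $V(y)=\rho^{-1}\sum_{i\le k}\ip{t_i}{g^{i-1}}^2$. Apply \eqref{bern} to $Y_i\chi(\Omega_i)$ and to the bounded part of the first term of \eqref{dec}. Together with the Gaussian tail bound this gives
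\begin{equation}\label{key}
\Pb\big(\{|\ip y{g^k-\Xi}|>C\sqrt{vu}\}\cap\{V(y)\le v\}\cap\Omega\big)\le Ce^{-u},\qquad v\ge\ell,\quad1\le u\le4\ell .
\end{equation}

\emph{Step 3: a rough bound for the predictions.} Take $y=q^n_i/\alpha_n\in H_{i-1}$. This vector is admissible and $|y|\le\alpha_n^{-1/2}$. On $\Omega$, the triangle inequality and \eqref{sw2} give
\[
\sqrt{V(y)}\le\sqrt\rho\sum_m2^{-m}|\gamma^m|\lesssim\sqrt\ell\sum_m\min\{1,2^{n-m}\}\lesssim(n+1)\sqrt\ell .
\]
Apply \eqref{key} with $k=i-1$ and $u=4\ell$, and take a union bound. Outside an event of probability $O(e^{-\ell})$,
\begin{equation}\label{rough}
|\ip{q^n_i}{g^{i-1}-\Xi}|\lesssim(n+1)\alpha_n\ell\lesssim(n+1)4^{-n}\rho\qquad\text{for all }i,n .
\end{equation}

\emph{Step 4: conclusion.} Now let $y=\sum_{i\le k}\ip\theta{v_i}e_i$, regarded as an element of $H_K$. Let $T$ be the associated operator from Lemma~\ref{para}. If \eqref{rough} holds, then
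\[
\sqrt{\rho V(y)}\le|T\Xi|+C\rho\sum_m(m+1)4^{-m}|\gamma^m|\le|T\Xi|+C\sqrt{\rho\ell}.
\]
Here $T\Xi=Tg^0+\sum_j\xi_jTe_j$. By Lemma~\ref{para}, both parts have expected norm $O(\sqrt{\rho\ell})$ and covariance of operator norm $O(\rho)$. Also $|\xi_jTe_j|\lesssim\sqrt{\rho/\ell}$. So \eqref{tal} with $u=\ell$ gives $|T\Xi|\lesssim\sqrt{\rho\ell}$ with probability at least $1-2e^{-\ell}$. Hence $V(y)\lesssim\ell$ with probability $1-O(e^{-\ell})$. The proposition follows from \eqref{key}, applied at time $K$.
\end{proof}

\section{Gaussian coupling of empirical distribution functions}

By Sklar's theorem, every law on $\R^d$ is the image of a law on $[0,1]^d$ with uniform marginals under the marginal quantile functions. The processes $D_N$ and $B$ of the original law are obtained by substituting the marginal distribution functions for the coordinates. We may therefore assume in this section that $\mu$ is a law on $[0,1]^d$ with uniform marginals.

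Let $W$ be the continuous centered Gaussian process with covariance $F(x\wedge y)$. It satisfies $\E(W(x)-W(y))^2\le\sum_i|x_i-y_i|$. The process $W-F\,W(\one)$ is a $\mu$-bridge independent of $W(\one)$. Fix a number $L\ge1$. By Dudley's bound and Gaussian concentration, every $\mu$-bridge satisfies
\begin{equation}\label{supB}
\Pb(\sup|B|>C\sqrt L)\le e^{-L}.
\end{equation}

\begin{defi}
A random function $\Delta$ on $[0,1]^d$ is \emph{$(R,\eps)$-small} if there is an event $\Omega$ with $\Pb(\Omega)\ge1-\eps$ such that $\sup|\Delta|\le RL$ on $\Omega$ and
\[
\big(\E|\Delta(x)|^p\chi(\Omega)\big)^{1/p}\le R\sqrt{Lp}\qquad\text{for all }x\text{ and all }p\ge1 .
\]
\end{defi}

When two such functions are added, both parameters add.

\subsection{Poisson processes}

\begin{prop}\label{poisson}
Let $2\le n\le e^L$ be real, and let $\mathcal N(x)$ be the number of points in $[0,x]$ of a Poisson process with intensity $n\mu$. The Poisson process can be coupled with $W$ such that $\Delta=\mathcal N-nF-\sqrt n\,W$ is $(C(\log n)^{d-1},Ce^{-L})$-small.
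\end{prop}

\begin{proof}
Choose $M=2^J$ with $n^2\le M<2n^2$. Divide the cube into cells of side $1/M$, indexed by $c\in\{1,\dots,M\}^d$, and order them so that $c_d$ is non-decreasing. Cut $[0,1)$ into consecutive intervals whose lengths are the masses of the cells. There is a measurable map $[0,1)\to[0,1]^d$ that sends each interval into its cell and Lebesgue measure to $\mu$. It thus suffices to couple a Poisson process of rate $n$ and a white noise on $[0,1)$.

Let $\ell=c_0L$, where $c_0=c_0(d)$ is large, and let $K=\lfloor e^\ell\rfloor$. Put $S_i=[(i-1)/K,i/K)$, and let $c(i)$ be the cell whose interval contains $(i-1)/K$. Apart from at most $M^d$ exceptional indices, $S_i$ lies in the interval of $c(i)$.

The point $(c(i)_1,\dots,c(i)_{d-1})$ lies in exactly $(J+1)^{d-1}$ dyadic boxes of $\{1,\dots,M\}^{d-1}$. Let $v_i$ be the normalized indicator vector of this family of boxes. Every anchored box in $\{1,\dots,M\}^{d-1}$ is a disjoint union of at most $(J+1)^{d-1}$ dyadic boxes. So for every grid point $x\in M^{-1}\{1,\dots,M\}^d$ there are $k$ and $\theta$ with $|\theta|\le1$ such that
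\begin{equation}\label{fact}
\chi(c(i)\le Mx)=(J+1)^{d-1}\chi(i\le k)\ip\theta{v_i},\qquad 1\le i\le K .
\end{equation}

Let $\rho_0=n/K$, let $\tau_0$ be the exit time of $\beta$ from $(-\rho_0,1-\rho_0)$, and put $\tau=\min\{\tau_0,\ell\}$. Then $\rho_0+\beta(\tau_0)$ is a Bernoulli variable with mean $\rho_0$, and $\E\tau_0=\rho_0(1-\rho_0)$. By \eqref{taumom},
\[
\E(\tau_0-\ell)_+\le\Pb(\tau_0>\ell)\le2\rho_0e^{-\ell/2}.
\]
Hence $\rho=\E\tau$ satisfies $0\le1-\rho/\rho_0\le\rho_0+2e^{-\ell/2}$.

Take $(\xi_i,g_i)$ from Proposition~\ref{sums}. Choose the white noise with value $g_i/\sqrt{\rho K}$ on $S_i$. Choose the Poisson process so that, on an event $\Omega_1$, it has $\rho_0+\xi_i$ points in every $S_i$ and no points in the exceptional intervals. The Bernoulli and Poisson laws with mean $\rho_0$ differ by at most $\rho_0^2$ in total variation. So this is possible with
\[
\Pb(\Omega_1^c)\le K(\rho_0^2+2\rho_0e^{-\ell/2})+nM^d/K\le e^{-L}.
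\]
On $\Omega_1$, and for a grid point $x$, the difference $\Delta(x)-\sum_{c(i)\le Mx}(\xi_i-g_i)$ is the sum of two terms. One is a constant of modulus at most $nM^d/K\le1$. The other is a centered Gaussian variable with standard deviation at most $\sqrt n(1-\sqrt{\rho/\rho_0})+\sqrt{nM^d/K}\le1$. Hence \eqref{fact} and Proposition~\ref{sums} give
\[
\Pb\big(\{|\Delta(x)|>CJ^{d-1}\sqrt{Lu}\}\cap\Omega_1\big)\le Ce^{-u},\qquad1\le u\le\ell .
\]
Remove from $\Omega_1$ these events with $u=\ell$, for all grid points. This costs probability $CM^de^{-\ell}\le Ce^{-L}$. On the remaining event the tail bound holds for all $u\ge1$, and the required estimates follow at the grid points.

For arbitrary $x$ let $\bar x\ge x$ be the nearest grid point above it. The set $[0,\bar x]\setminus[0,x]$ is covered by $d$ grid slabs of mass $1/M$. The probability that some grid slab contains at least $j\ge2$ Poisson points is at most $dM(n/M)^j\le8d\,2^{-j}$. By Dudley's bound, $\sup_x\sqrt n|W(\bar x)-W(x)|$ has expectation $O(\sqrt{n\log M/M})=O(1)$, and the variances involved are $O(1)$. Therefore $Y=\sup_x|\Delta(\bar x)-\Delta(x)|$ satisfies $\Pb(Y>Cu)\le Ce^{-u}$ for $u\ge1$. On the event $Y\le CL$ its $p$th moment norm is $O(\min\{p,L\})=O(\sqrt{Lp})$. This completes the proof.
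\end{proof}

\subsection{Samples of fixed size}

We come to the main upper bound.

\begin{thm}\label{upper}
Let $d\ge2$ and $A\ge1$. There is a constant $C=C(d,A)$ with the following property. For every law $\mu$ on $\R^d$ and every $N\ge2$ there are a coupling of the sample with a $\mu$-bridge $B$ and an event $\Omega$ with $\Pb(\Omega)\ge1-CN^{-A}$ such that
\[
\sup_{x\in\R^d}|D_N(x)-\sqrt NB(x)|\le C(\log N)^d\qquad\text{on }\Omega
\]
and, for all $x\in\R^d$ and $p\ge1$,
\[
\big(\E|D_N(x)-\sqrt NB(x)|^p\chi(\Omega)\big)^{1/p}\le C\sqrt p\,(\log N)^{d-1/2}.
\]
\end{thm}

\begin{proof}
Put $L=(A+1)\log N$, $n_0=N$ and $n_{k+1}=8\sqrt{n_kL}$. Then $n_k=64L(N/(64L))^{2^{-k}}$. The first index $k_*$ with $n_{k_*}\le128L$ satisfies $k_*\lesssim\log(2L)$.

We show by downward induction on $k\le k_*$ that for every integer $0\le n\le n_k$ there is a coupling for which $D_n-\sqrt nB$ is $(R_k,\eps_k)$-small, where $R_{k_*}=C$, $\eps_{k_*}=Ce^{-L}$ and
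\begin{equation}\label{recR}
R_k=R_{k+1}+C(\log n_k)^{d-1},\qquad\eps_k=\eps_{k+1}+Ce^{-L}.
\end{equation}
For $n\le128L$ any coupling will do, by $|D_n|\le n$, Hoeffding's inequality and \eqref{supB}.

Let $128L<n\le n_k$. Put $t=4\sqrt{nL}\le n/2$ and $n'=n-t$. Apply Proposition~\ref{poisson} with intensity $n'\mu$, and write $\nu=\mathcal N(\one)$, $Z=W(\one)$ and $B^0=W-FZ$. Let
\[
r=(n-\nu)_+,\qquad r^*=(t-\sqrt{n'}Z)_+ .
\]
Conditionally on all this, draw a sample of size $r$ with discrepancy function $D'_r$, together with a $\mu$-bridge $B'$. Use the coupling of the induction hypothesis if $r\le n_{k+1}$, and any coupling otherwise. The conditional law of $B'$ is always the same, so $B'$ is independent of $W$. By conditioning on $Z$ we see that
\[
B:=\frac{\sqrt{n'}B^0+\sqrt{r^*}B'}{\sqrt{n'+r^*}}
\]
is a $\mu$-bridge. List the Poisson points in random order, append the $r$ new points, and keep the first $n$. These are independent with law $\mu$.

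With probability $1-O(e^{-L})$ we have $|\nu-n'|\le t/2$, $|Z|\le2\sqrt L$ and $\sup(|B|+|B'|)\le C\sqrt L$. On this event $r,r^*\in[t/2,3t/2]$, so $r\le n_{k+1}$. Moreover $r^*-r=\Delta(\one)$ and
\[
D_n-\sqrt nB=\big(\Delta-F\Delta(\one)\big)+\big(D'_r-\sqrt rB'\big)+(\sqrt r-\sqrt{r^*})B'+(\sqrt{n'+r^*}-\sqrt n)B .
\]
The third term is bounded by $|\Delta(\one)|\sup|B'|/\sqrt t\lesssim|\Delta(\one)|$, since $t\ge L$. The fourth is bounded by $|Z|\sup|B|\lesssim|Z|\sqrt L$, since $n'+r^*=n-\sqrt{n'}Z$. Proposition~\ref{poisson} and the induction hypothesis now give \eqref{recR}.

Since $d\ge2$,
\[
R_0\lesssim\sum_{k\le k_*}\big(2^{-k}\log N+\log(64L)\big)^{d-1}\lesssim(\log N)^{d-1}.
\]
Also $\eps_0\lesssim(k_*+1)e^{-L}\lesssim N^{-A}$. This proves the theorem.
\end{proof}

\section{The lower bound and the optimal rate}

\subsection{Piecewise linear test functions}

Let $\psi$ be the continuous function supported in $[0,1]$ that is linear between the multiples of $1/4$, takes values proportional to $0,1,-2,1,0$ at these points, and satisfies $\int\psi^2=1$. It is orthogonal to affine functions, and $\psi'$ is orthogonal to constants. Hence the functions $\psi(4^j\cdot-m)$ with $j\ge0$ and $0\le m<4^j$ are orthogonal, and so are their derivatives.

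For a $4$-adic box $R\subset[0,1]^d$ let $\psi_R$ be the corresponding tensor product. Let $\Psi_k$ be the span of the $\psi_R$ with $R$ of volume $4^{-k}$. These boxes have $s_k=\binom{k+d-1}{d-1}\asymp k^{d-1}$ different shapes. Write $\partial=(-1)^d\partial_1\cdots\partial_d$. The spaces $\partial\Psi_k$ are mutually orthogonal, and $\phi=\sum_Ra_R\psi_R\in\Psi_k$ satisfies
\begin{equation}\label{norms}
\|\phi\|_{L_2}^2=4^{-k}\sum_Ra_R^2,\qquad\|\partial\phi\|_{L_2}^2\lesssim4^k\sum_Ra_R^2,\qquad\|\phi\|_{L_\infty}^2\lesssim s_k\sum_Ra_R^2 .
\end{equation}
Since $\phi(z)=\int_{[z,\one]}\partial\phi$, the coefficients of the discrepancy function are integration errors:
\begin{equation}\label{parts}
\int_{[0,1]^d}D_N(x)\,\partial\phi(x)\,\mathrm dx=\sum_{i=1}^N\Big(\phi(X_i)-\int\phi\,\mathrm d\mu\Big).
\end{equation}
Compare the relation between Haar coefficients and Faber functions in \cite[Lemma 5.2]{HMOU}.

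\begin{lem}\label{law}
Let $d\ge2$. There are an integer $k_0\ge1$, a law $\mu$ on $[0,1]^d$, numbers $\omega_l\in[e^{-Cl},1]$, and non-empty finite families $(\phi_z)_{z\in P'_l}$ in $\Psi_{k_0l}$, $l\ge1$, with the following properties.

{\rm(i)} For $z\in P'_l$ we have $\|\phi_z\|_{L_\infty}\lesssim1$. Under $\mu$, the function $\phi_z$ has variance at most $2\omega_l$ and third central moment at least $\omega_l/4$.

{\rm(ii)} If $|c_z|\le1$, then $\big\|\sum_{z\in P'_l}c_z\,\partial\phi_z\big\|_{L_2}\lesssim\#P'_l/s_{k_0l}$.
\end{lem}

\begin{proof}
Let $\eps=10^{-3}$. For $k=k_0l$ put $M_l=\lceil\eps s_k4^k\rceil$. If $k_0$ is large, then $\sum_{l'<l}M_{l'}\le\eps M_l$. We successively choose sets $P_l$ of $M_l$ points and functions $\phi_z$, $z\in P_l$, with $\|\phi_z\|_{L_2}^2\le1/M_l$.

Consider the kernel $G(x,y)=s_k^{-1}\sum_R\psi_R(x)\psi_R(y)$, summed over the boxes of volume $4^{-k}$. Orthogonality gives $\iint G^2=(s_k4^k)^{-1}$. If $h$ is the $1$-periodic extension of $\psi^2$, then
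\[
G(x,x)=s_k^{-1}\sum_{j_1+\dots+j_d=k}\ \prod_{i=1}^dh(4^{j_i}x_i).
\]
The function $h$ is Lipschitz with mean one, so $\int_0^1h(4^ax)h(4^bx)\,\mathrm dx=1+O(4^{-|a-b|})$. Each value of $j_i$ occurs for $O(k^{d-2})$ shapes. It follows that $\int(G(x,x)-1)^2\,\mathrm dx\lesssim1/k$.

Let $P_l$ consist of $M_l$ independent uniform points, and let $G_l=(G(z,z'))_{z,z'\in P_l}$. For large $k_0$ the preceding estimates give $\E\|G_l-I\|_{HS}^2\le2\eps M_l$. By Markov's inequality we can fix $P_l$ such that
\begin{equation}\label{choice}
\|G_l-I\|_{HS}^2\le8\eps M_l,\qquad\frac1{M_l}\sum_{z'\in P_l}\ \sum_{z\in P_{l'}}\phi_z(z')^2\le2^{l-l'+2}\quad\text{for all }l'<l .
\end{equation}
At most $32\eps M_l$ eigenvalues of $G_l$ are below $1/2$. For $c\in\R^{P_l}$ in the span of the remaining eigenvectors, put
\[
\mathcal Ic=\sum_{z\in P_l}(G_l^{-1}c)_z\,G(z,\cdot)\in\Psi_k ,
\]
where the inverse is taken on that span. This function equals $c$ on $P_l$, and its coefficients satisfy
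\begin{equation}\label{coef}
\sum_Ra_R^2=s_k^{-1}\ip c{G_l^{-1}c}\le2|c|^2/s_k .
\end{equation}
Those $c$ for which $\mathcal Ic$ also vanishes on $\bigcup_{l'<l}P_{l'}$ form a subspace of $\R^{P_l}$ of codimension at most $33\eps M_l$. Let $\pi$ be the orthogonal projection onto it, and let $\phi_z$ be the image under $\mathcal I$ of the column of $\pi$ with index $z$. By \eqref{norms} and \eqref{coef},
\begin{equation}\label{phi}
\|\phi_z\|_{L_2}^2\le\frac1{M_l},\qquad\|\phi_z\|_{L_\infty}\lesssim1,\qquad\Big\|\sum_{z\in P_l}c_z\,\partial\phi_z\Big\|_{L_2}^2\lesssim\frac{M_l}{s_k^2}\sum_zc_z^2 .
\end{equation}
This completes the inductive choice.

We have $\sum_{z'\in P_l}\phi_z(z')^2=\pi_{zz}\le1$ and $\sum_z(1-\pi_{zz})\le33\eps M_l$. So at least half of the points $z\in P_l$ have $\pi_{zz}\ge0.9$. For these points,
\begin{equation}\label{cube}
\sum_{z'\in P_l}\phi_z(z')^3\ge\pi_{zz}^3-(\pi_{zz}-\pi_{zz}^2)^{3/2}\ge\tfrac12 .
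\end{equation}

For a small constant $\lambda=\lambda(d)\le1/4$ put
\[
\omega_l=\frac{(1-\lambda)\lambda^{l-1}}{M_l},\qquad\mu=\sum_{l\ge1}\omega_l\sum_{z\in P_l}\delta_z .
\]
Let $\mu_{>l}$ be the part of this sum with index greater than $l$. By \eqref{choice},
\[
\sum_{z\in P_l}\int\phi_z^2\,\mathrm d\mu_{>l}\le4M_l\omega_l\sum_{j\ge1}(2\lambda)^j\le16\lambda M_l\omega_l .
\]
Hence there is $P'_l\subset P_l$ with $\#P'_l\ge M_l/4$ on which \eqref{cube} holds and $\int\phi_z^2\,\mathrm d\mu_{>l}\le64\lambda\omega_l$. Property (ii) follows from \eqref{phi}.

The function $\phi_z$ is bounded and vanishes on the earlier point sets. For small $\lambda$ and $z\in P'_l$ we therefore have $\int\phi_z^2\,\mathrm d\mu\le2\omega_l$ and $\int\phi_z^3\,\mathrm d\mu\ge\omega_l/3$. Centering changes the third moment by $O(\omega_l^{3/2})$. Since $\omega_l\le1/M_1$, property (i) holds if $k_0$ is large.
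\end{proof}

\subsection{The optimal rate}

\begin{thm}\label{lower}
Let $d\ge2$. There is a law $\mu$ on $[0,1]^d$ such that, for all sufficiently large $N$,
\[
\mathcal E_N(\mu,L_2)\gtrsim(\log N)^{d-1/2}.
\]
\end{thm}

\begin{proof}
Take $\mu$ from Lemma~\ref{law}. Let $z\in P'_l$ and $m_l=N\omega_l$. Denote the variance and the third central moment of $\phi_z$ by $\sigma^2$ and $\varkappa$. Then $\sigma^2\le2\omega_l$ and $\varkappa\asymp\omega_l$, and the fourth central moment is $O(\omega_l)$. Let $S$ be the sum in \eqref{parts} with $\phi=\phi_z$. If $m_l$ exceeds a large constant $m_0$, Taylor's formula for the characteristic function of one summand gives
\[
\E\,e^{\mathrm iS/\sqrt{m_l}}=\exp\Big(-\frac{\sigma^2}{2\omega_l}-\frac{\mathrm i\varkappa}{6\omega_l\sqrt{m_l}}+O\Big(\frac1{m_l}\Big)\Big).
\]
Taking imaginary parts, we find
\begin{equation}\label{sine}
-\sqrt{m_l}\ \E\sin(S/\sqrt{m_l})\gtrsim1 .
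\end{equation}
Since $\omega_l\ge e^{-Cl}$, the condition $m_l\ge m_0$ holds for all $l\le l_N$, where $l_N\asymp\log N$.

Define $\Phi:L_2([0,1]^d)\to\R$ and a number $\Theta$ by
\[
\Phi(Y)=-\sum_{l\le l_N}\frac{s_{k_0l}^2}{\#P'_l}\sum_{z\in P'_l}\sqrt{m_l}\,\sin\frac{\ip Y{\partial\phi_z}}{\sqrt{m_l}},\qquad
\Theta=\sum_{l\le l_N}s_{k_0l}^2\asymp(\log N)^{2d-1}.
\]
By \eqref{parts} and \eqref{sine}, $\E\Phi(D_N)\gtrsim\Theta$. The function $\Phi$ is odd and the law of $B$ is symmetric, so $\E\Phi(\sqrt NB)=0$.

The gradient of the $l$th summand of $\Phi$ lies in $\partial\Psi_{k_0l}$. By Lemma~\ref{law}(ii) its norm is $O(s_{k_0l})$ at every point. These spaces are orthogonal, so $\Phi$ has Lipschitz constant $O(\sqrt\Theta)$. For every coupling we conclude that
\[
\Theta\lesssim\E\big(\Phi(D_N)-\Phi(\sqrt NB)\big)\lesssim\sqrt\Theta\ \E\|D_N-\sqrt NB\|_{L_2}.\qedhere
\]
\end{proof}

\begin{cor}
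Let $d\ge2$ and $2\le p<\infty$. For all sufficiently large $N$,
\[
\sup_\mu\mathcal E_N(\mu,L_p)\asymp(\log N)^{d-1/2},\qquad
(\log N)^{d-1/2}\lesssim\sup_\mu\mathcal E_N(\mu,L_\infty)\lesssim(\log N)^d ,
\]
where $\mu$ ranges over all laws on $[0,1]^d$.
\end{cor}

\begin{proof}
The lower bounds follow from Theorem~\ref{lower}. For the upper bounds apply Theorem~\ref{upper} with $A=2$, and use Jensen's inequality and Fubini's theorem on $\Omega$. Since $\E\sup|D_N-\sqrt NB|^2\lesssim N^2$, the complement of $\Omega$ contributes $O(1)$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{rem}
(i) For the law in Theorem~\ref{lower}, every coupling has a point $x$ with $\E|D_N(x)-\sqrt NB(x)|^2\gtrsim(\log N)^{2d-1}$. So the power of $\log N$ in the pointwise bound of Theorem~\ref{upper} cannot be lowered. This law is purely atomic, and we make no claim of optimality for a particular regular law such as the uniform one.

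(ii) The exponent $d-1/2$ also governs Tusn\'ady's problem on the combinatorial discrepancy of boxes. See \cite{Ni} for the upper bound and \cite{Wei,Wen,Lei} for the recent lower bounds. Those lower bounds concern the uniform norm and are not used here.
\end{rem}

\end{document}
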